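\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\HH}{{\mathcal H}}

\begin{document}

\title{Operator norm approximation of time-varying systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation in the operator norm of a causal time-varying
linear system by systems with few states. We prove that an error $C\lambda$
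can be achieved with at most $\sum_i\min(1,\sigma_i(t)/\lambda)$ states at
each time $t$, where $\sigma_i(t)$ are the Hankel singular values and $C$ is
an absolute constant. This determines, up to absolute constants, the worst
error for every prescribed decay of the singular values. It also leads to a
construction, by semidefinite programming, of a system or a quasiseparable
matrix of order $O(k/\varepsilon)$ whose error is at most $1+\varepsilon$
times the least error of order $k$. No constant depends on the horizon or on
the number of inputs and outputs.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with model reduction for linear systems whose coefficients
vary arbitrarily in time. Such a system $T$ is to be replaced by one with at
most $r$ states, and the error is measured in the operator norm. One wants to
know how large the least error $e_r(T)$ can be, given the Hankel singular
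values, and how to find a reduced system which nearly attains it. For
time-invariant systems the theory starts with Adamjan, Arov and Krein
\cite{AAK}. Enns \cite{En} and Glover \cite{Gl} bounded the error in terms of
the sum of the discarded singular values, and for scalar functions the exact
rates of uniform rational approximation were found by Pekarskii (see
\cite{Pk}, \cite{Pe}). For time-varying systems Dewilde and van der Veen
\cite{DV1}, \cite{DV2} solved the problem in the Hankel norm, which does not
control the operator norm. Balanced truncation of such systems goes back to
1983 (see \cite{SSV}), and its error in the operator norm was estimated by Lall
and Beck \cite{LB} and by Sandberg and Rantzer \cite{SR}. These estimates
depend on how the discarded values vary in time, and may be infinite on an
infinite horizon (see also \cite{AF}). In the language of matrices, the second
question asks for quasi-optimal approximation by quasiseparable matrices. For
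the related hierarchical formats such a result was obtained in \cite{Am}, in
the Frobenius norm and with a factor which grows with the size of the matrix.\\

We answer the first question up to absolute constants, and the second one
at the price of a constant factor in the number of states. Our main result,
Theorem \ref{main}, bounds the number of states needed at time $t$ in terms of
the Hankel singular values $\sigma_i(t)$ at that time alone. It implies that
\begin{equation}\label{intro}
e_r(T)\le C\,\sup_t\ \min_{0\le k\le r}\ \frac1{r-k+1}\sum_{i>k}\sigma_i(t),
\end{equation}
and this is sharp for every prescribed decay of the singular values (Theorem
\ref{sharp}). Thus the error is governed by a mean of the tail, which can be
smaller than its sum by a factor of order $r$. The same gain allows us to round
a convex relaxation of the problem. For every $\theta>0$ we construct an
approximant of order at most $(1+\theta)k$ whose error is at most
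$(1+C/\theta)e_k(T)$ (Theorem \ref{algo}). The constants are explicit but
large. We do not obtain an absolute approximation factor at order exactly $k$.\\

The paper is arranged as follows. Section \ref{sec2} fixes the notation and
recalls the theorem of Dewilde and van der Veen. In Section \ref{sec3} we refine
this theorem by an estimate of the anticausal part of the error. In Section
\ref{sec4} a time-varying system is written as a sum of two operators, each
built along a forest of time intervals. Operators of this kind are approximated
in Section \ref{sec5}. The error bounds and their sharpness are proved in
Section \ref{sec6}, and nearly optimal approximants are constructed in Section
\ref{sec7}.\\

Several of our tools have known models. Section \ref{sec3} uses indefinite
forms in the manner of Ball and Helton \cite{BH} to extend an estimate from
\cite{Gl}. Proposition \ref{atoms} is a counterpart of the decomposition of
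trace class Hankel operators due to Peller and to Coifman and Rochberg (see
\cite{Pe}, \cite{CR}), and Lemma \ref{forests} plays the part of two shifted
dyadic grids (see \cite{Me}). The argument of Section \ref{sec5} is an operator
form of the subdivision method of Birman and Solomjak \cite{BS}. It uses the
trace of a resolvent as a potential, as in \cite{BSS}, together with shorted
operators \cite{An}. A mean of the tail as in \eqref{intro} occurs in matrix
sketching \cite{GLPW}, and the trace norm was proposed as a substitute for the
order of a system in \cite{FHB}.

\section{Time-varying systems and Hankel operators}
\label{sec2}
We recall the setting of \cite{DV2}. Let
\[
\X=\X_1\oplus\cdots\oplus\X_N,\qquad \Y=\Y_1\oplus\cdots\oplus\Y_N
\]
be finite-dimensional Hilbert spaces of input and output signals. An infinite
horizon and continuous time are treated in Remark \ref{nests}. In both spaces
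$P_t$ denotes the projection onto the first $t$ summands, and $1$ denotes the
identity operator. With a block matrix $T=(T_{ij}):\X\to\Y$ we associate its
lower and upper corners
\[
H_t(T)=(1-P_t)TP_t,\qquad G_t(T)=P_tT(1-P_t)=H_t(T^*)^*.
\]
They vanish for $t=0$ and $t=N$. We write $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$
for the singular values of an operator $A$, completed by zeros, and $\|A\|$,
$\|A\|_2$, $\|A\|_1$ for its operator, Hilbert--Schmidt and trace norms.

\begin{definition}
The matrix $T$ is causal if $G_t(T)=0$ for all $t$, that is, if it is block
lower triangular. The numbers $\sigma_i(t)=\sigma_i(H_t(T))$ are its Hankel
singular values.
\end{definition}

A causal $T$ is the map $u\mapsto y$ of a system
\[
x_t=A_tx_{t-1}+B_tu_t,\qquad y_t=C_tx_{t-1}+D_tu_t,\qquad x_0=0,
\]
and in a minimal realization the state $x_t$ has dimension $\rank H_t(T)$ for
every $t$. We call $\max_t\rank H_t(T)$ the order of $T$ and set
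\[
e_r(T)=\inf\{\|T-T'\|\ :\ T'\text{ is causal and of order at most }r\}.
\]
Since $\|H_t(T-T')\|\le\|T-T'\|$, we always have
\begin{equation}\label{trivial}
e_r(T)\ge\sup_t\sigma_{r+1}(t).
\end{equation}
In the Hankel norm $\max_t\|H_t(\cdot)\|$ this is the only obstruction.

\begin{theorem}[Dewilde and van der Veen \cite{DV1}]\label{dv}
Let $T$ be causal and let $\lambda>0$ be different from all the $\sigma_i(t)$.
There is a causal $T'$ such that, for all $t$,
\[
\|H_t(T-T')\|\le\lambda,\qquad \rank H_t(T')\le\#\{i:\sigma_i(t)>\lambda\}.
\]
\end{theorem}

The two norms are not uniformly comparable. The strictly lower triangular
matrix with entries $1/(i-j)$ has Hankel norm at most $\pi$, while its operator
norm grows like $\log N$.

\section{Contractive completions}
\label{sec3}
By Arveson's distance formula \cite{Ar}, the strictly lower triangular part of
the error in Theorem \ref{dv} can be completed to a matrix of norm at most
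$\lambda$. We need a completion whose upper corners are controlled by the
discarded singular values only. We begin with a fact from linear algebra.

\begin{lemma}\label{forms}
Let $q$ be a Hermitian form with exactly $r$ negative squares on a
finite-dimensional space $\V$, and let $q\ge0$ on a subspace $\K$. Let $d\ge r$
and extend $q$ to $\V\oplus\mathbb C^d$ by $q(x,a)=q(x)+\|a\|^2$. Then $\K$ is
contained in a subspace $\K'$ of codimension $r$ in $\V\oplus\mathbb C^d$ on
which $q$ is nonnegative and has rank at most $\dim\K'-r$.
\end{lemma}

\begin{proof}
Write $\V=\V_+\oplus\V_-\oplus\V_0$, with $\dim\V_-=r$ and with inner products
such that $q(x)=\|x_+\|^2-\|x_-\|^2$. Since $\|x_-\|\le\|x_+\|$ on $\K$, there is
a contraction $C:\V_+\to\V_-$ such that $x_-=Cx_+$ on $\K$. Choose
$D:\mathbb C^d\to\V_-$ with $CC^*+DD^*=1$ and set
\[
\K'=\{(x,a):x_-=Cx_++Da\}.
\]
On $\K'$ the form equals $\|x_+\|^2+\|a\|^2-\|Cx_++Da\|^2$. The assertion
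follows because the row $(C\ \ D)$ is a coisometry of rank $r$.
\end{proof}

\begin{proposition}\label{completion}
Let $T$ be a block matrix, let $\lambda>0$, and let $r_t$ be the number of
singular values of $H_t(T)$ which exceed $\lambda$. There is a block matrix $U$
with $\|U\|\le\lambda$ such that, for all $t$ and all $i\ge1$,
\[
\rank H_t(T-U)\le r_t,\qquad \sigma_i(G_t(U))\le\sigma_{r_t+i}(H_t(T)).
\]
\end{proposition}

\begin{proof}
We may take $\lambda=1$. We add to each $\X_j$ an auxiliary summand of dimension
$\dim\X$. We then add to each $\Y_j$ an auxiliary summand whose dimension is
that of the enlarged $\X$, and extend $T$ by zero. It suffices to construct $U$
for the enlarged spaces, since compression to the original ones preserves the
required properties.

Let $\V_t=P_t\X$. The form $q_t(x)=\|x\|^2-\|H_t(T)x\|^2$ on $\V_t$ has $r_t$
negative squares. Starting from $\K_0=0$, we construct subspaces
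$\K_t\subset\V_t$ of codimension $r_t$ and operators $A_t:\K_t\to P_t\Y$ such
that:
\begin{enumerate}
\item[(a)] $\|A_tx\|^2=q_t(x)$ on $\K_t$, and $\rank A_t\le\dim\V_t-2r_t$;
\item[(b)] $\K_{t-1}\subset\K_t$, and $A_tx=A_{t-1}x\oplus(Tx)_t$ for
$x\in\K_{t-1}$;
\item[(c)] $P_{t-1}A_t\K_t\subset A_{t-1}\K_{t-1}$.
\end{enumerate}
Suppose that $\K_{t-1}$ and $A_{t-1}$ are given. On $\V_{t-1}$ we have
$q_t(x)=q_{t-1}(x)+\|(Tx)_t\|^2$. Hence the formula in (b) defines $A_t$ on
$\K_{t-1}$, and $q_t(x)=\|A_tx\|^2\ge0$ there. Let $\K_t\supset\K_{t-1}$ be given
by Lemma \ref{forms}, with the auxiliary summand of $\X_t$ in the role of
$\mathbb C^d$. As $q_t\ge0$ on $\K_t$, the subspace $\K_{t-1}$ has a complement
in $\K_t$ which is orthogonal to it with respect to $q_t$. On this complement we
let $A_t$ be any operator with values in the auxiliary summand of $\Y_t$ and with
$\|A_tx\|^2=q_t(x)$. Then (a), (b) and (c) hold.

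Since $r_N=0$, the operator $U=A_N$ is an isometry defined on all of $\X$. By
(b), $Ux=A_tx+H_t(T)x$ for $x\in\K_t$. So $H_t(T-U)$ vanishes on $\K_t$, and its
rank is at most $r_t$.

Now fix $t$. By (c), the range of $P_tU$ lies in $\mathcal R=A_t\K_t$, and by (a)
the number $m=\dim\V_t-\dim\mathcal R$ is at least $2r_t$. Let
$B:\V_t\to\mathcal R$ be the restriction of $P_tU$. As $U$ is an isometry,
\[
H_t(U)^*H_t(U)=1-B^*B\ \text{ on }\V_t,\qquad
G_t(U)G_t(U)^*\le1-BB^*\ \text{ on }\mathcal R.
\]
The eigenvalues of $1-B^*B$, in decreasing order, are $m$ ones followed by the
eigenvalues of $1-BB^*$. Therefore
\[
\sigma_i(G_t(U))\le\sigma_{i+m}(H_t(U))\le\sigma_{i+2r_t}(H_t(U))
\le\sigma_{i+r_t}(H_t(T)),
\]
where the last inequality holds because $\rank H_t(T-U)\le r_t$.
\end{proof}

\begin{corollary}\label{causalize}
For every block matrix $K$ there is a causal $K'$ such that
\[
\|K-K'\|\le\max_t\|G_t(K)\|,\qquad
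\rank H_t(K')\le\rank H_t(K)+\rank G_t(K)\quad\text{for all }t.
\]
\end{corollary}

\begin{proof}
We may assume that $\lambda=\max_t\|G_t(K)\|$ is positive. We apply Proposition
\ref{completion} to $K^*$. All $r_t$ are zero, so $K'=K-U^*$ is causal and
$\rank H_t(U^*)=\rank G_t(U)\le\rank G_t(K)$.
\end{proof}

\section{Decomposition along two forests}
\label{sec4}
In this section we pass from the linear order of time to a hierarchical one. An
interval is a nonempty set of consecutive integers in $\{1,\ldots,N-1\}$. We say
that a block matrix $M$ is carried by an interval $I$ if $M_{ij}=0$ unless
$i-1\in I$ and $j\in I$. In this case
\begin{equation}\label{carried}
H_t(M)=0\quad\text{and}\quad G_t(M)=0\qquad\text{for }t\notin I.
\end{equation}

\begin{proposition}\label{atoms}
Every strictly lower triangular block matrix $F$ can be written as
$F=\sum_IM_I$, where $M_I$ is carried by the interval $I$ and
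\begin{equation}\label{load}
\sum_{I\ni t}\|M_I\|_1\le6\,\|H_t(F)\|_1,\qquad 1\le t<N.
\end{equation}
\end{proposition}

\begin{proof}
Consider the vectors of $\mathbb R^{N-1}$ which dominate, coordinatewise, the
left side of \eqref{load} for some decomposition of $F$. They form a closed
convex subset of the positive orthant, stable under the addition of nonnegative
vectors. If the right side of \eqref{load} were not in this set, it would be
strictly separated from it by a linear functional with nonnegative coefficients
$w_t$, and after a small perturbation all $w_t$ would be positive. So it suffices
to find, for given $w_t>0$, a decomposition such that
\begin{equation}\label{weighted}
\sum_Iw(I)\|M_I\|_1\le6\sum_tw_t\|H_t(F)\|_1,\qquad
\text{where }w(I)=\sum_{t\in I}w_t.
\end{equation}

Put $x_j=w_1+\cdots+w_{j-1}$ for $1\le j\le N$. For $x\in\mathbb R$ and $\rho>0$
let $M(x,\rho)$ be obtained from $F$ by keeping the entries $F_{ij}$ with
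\[
\rho\le x_i-x<4\rho,\qquad \rho\le x-x_j<4\rho,
\]
and replacing the others by zero. If $M(x,\rho)\ne0$, let $j_0$ be the first
column and $i_0$ the last row kept. Then $M(x,\rho)$ is carried by
$I(x,\rho)=[j_0,i_0-1]$, and $w(I(x,\rho))=x_{i_0}-x_{j_0}\le8\rho$.

Let $i>j$. The substitution $x=x_j+a(x_i-x_j)$ shows that the pairs $(x,\rho)$
for which $F_{ij}$ is kept form a set whose measure with respect to
$\rho^{-2}d\rho\,dx$ is
\[
\kappa=2\int_{1/5}^{1/2}\Bigl(\frac4{1-a}-\frac1a\Bigr)da
=8\log\frac85-2\log\frac52>1.92.
\]
This does not depend on $i$ and $j$. Hence $F=\sum_IM_I$, where
\[
M_I=\frac1\kappa\iint_{I(x,\rho)=I}M(x,\rho)\,\frac{d\rho\,dx}{\rho^2}.
\]

For $x_t<x<x_{t+1}$ the matrices $M(x,4^n\rho)$, $n\in\mathbb Z$, are blocks of
$H_t(F)$ in mutually disjoint rows and columns. So the sum of their trace norms
is at most $\|H_t(F)\|_1$. For $x$ outside $[x_1,x_N]$ they vanish. Thus
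\[
\sum_Iw(I)\|M_I\|_1
\le\frac8\kappa\int_{\mathbb R}\int_1^4\sum_n\|M(x,4^n\rho)\|_1
\frac{d\rho}\rho\,dx
\le\frac{8\log4}\kappa\sum_tw_t\|H_t(F)\|_1.
\]
Since $8\log4<11.1<6\kappa$, we obtain \eqref{weighted}.
\end{proof}

\begin{definition}
A finite list of intervals, possibly with repetitions, is a forest if any two of
its members are nested or disjoint.
\end{definition}

\begin{lemma}\label{forests}
Let $I_1,\ldots,I_n$ be intervals and let $m(t)=\#\{\nu:t\in I_\nu\}$. There are
intervals $J_\nu\supset I_\nu$ and a partition of the indices into two classes
with the following properties. In each class the $J_\nu$ form a forest, and for
every $t$ at most $6m(t)$ indices of the class satisfy $t\in J_\nu$.
\end{lemma}

\begin{proof}
We remove the $I_\nu$ from the list in stages. At a given stage let $\Omega$ be
the union of the remaining intervals, and call a set of integers separated if no
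remaining interval contains two of its points. We maintain a separated set of
marks, colored alternately red and blue. Initially the marks are $-1,0,N,N+1$.
Marks are never deleted or recolored. A gap is a segment $[p,p']$ between two
consecutive marks, endpoints included. A stage consists of three steps.

First, if a gap contains four separated points $q_1<q_2<q_3<q_4$ of $\Omega$, we
add $q_2$ and $q_3$ to the marks, and color them so as to keep the alternation.
The marks remain separated, since an interval containing $p$ and $q_2$ contains
$q_1$, and an interval containing $q_3$ and $p'$ contains $q_4$. We repeat this as
long as possible.

Next, in each gap we take the first point of $\Omega$ and select, among the
remaining intervals containing it, one which extends farthest to the right. We
continue with the first point of $\Omega$ in the gap which lies beyond this
interval, and so on. The points so obtained are separated. Hence at most three
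intervals are selected for each gap, and each of them meets that gap. Together
the selected intervals cover $\Omega$.

Finally, a selected interval $I_\nu$ contains at most one mark. If it contains no
red mark, we put $\nu$ in the red class, and let $J_\nu$ be the largest interval
such that $I_\nu\subset J_\nu\subset\Omega\setminus\{\text{red marks}\}$.
Otherwise it contains no blue mark, and we do the same with blue in place of
red. The selected intervals are then removed.

The set $\Omega\setminus\{\text{red marks}\}$ decreases from one stage to the
next, so the $J_\nu$ of the red class form a forest. At a given stage, the
selected $I_\nu$ of the red class with $t\in J_\nu$ all lie strictly between the
same two consecutive red marks. They were therefore selected for one of the two
gaps between these marks, and there are at most six of them. There are none if
$t\notin\Omega$. Each stage with $t\in\Omega$ removes an interval containing $t$,
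so there are at most $m(t)$ such stages. The same argument applies to the blue
class.
\end{proof}

\section{Approximation on a forest}
\label{sec5}
We now show that, along every branch of a forest simultaneously, trace can be
exchanged for rank. Let $\HH=\bigoplus_t\HH_t$ be a finite-dimensional Hilbert
space and let $\HH_J=\bigoplus_{t\in J}\HH_t$. Operators on $\HH_J$ are extended
by zero to $\HH$.

\begin{proposition}\label{tree}
Let $J_1,\ldots,J_n$ be a forest and let $0<\delta<\frac12$. Let $M_\nu\ge0$ be
operators on $\HH_{J_\nu}$ with $\tr M_\nu\le\delta$, and put
$c=4\delta/(1-2\delta)$. There are operators $K_\nu\ge0$ on $\HH_{J_\nu}$ such
that
\[
0\le\sum_\nu(M_\nu-K_\nu)\le1,\qquad
\sum_{\nu:\,t\in J_\nu}\rank K_\nu\le c\,\#\{\nu:t\in J_\nu\}
\quad\text{for all }t.
\]
\end{proposition}

\begin{proof}
We prove by induction on $n$ that for every operator $\Phi\ge0$ on $\HH$ one can
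achieve
\begin{gather}
0\le\sum_\nu(M_\nu-K_\nu)\le(1+\Phi)^{-1},\label{ind1}\\
\sum_{\nu:\,t\in J_\nu}\rank K_\nu\le\tr\Phi+c\,\#\{\nu:t\in J_\nu\}
\quad\text{for all }t.\label{ind2}
\end{gather}
The proposition is the case $\Phi=0$. For $n=0$ there is nothing to prove.

We first separate the trees of the forest. Let $Q_1,\ldots,Q_l$ be the
projections corresponding to its distinct maximal intervals, and let
$Q_0=1-\sum_{a\ge1}Q_a$. If $\tr Q_a\Phi>0$, put
\[
p_a=\frac{\tr Q_a\Phi}{\tr\Phi},\qquad \Phi_a=\frac1{p_a}Q_a\Phi Q_a,
\]
and otherwise put $p_a=0$, $\Phi_a=0$. Then $\tr\Phi_a\le\tr\Phi$ for every $a$.
Since $\sum_ap_a\le1$, the Cauchy--Schwarz inequality gives
\[
\|\Phi^{1/2}x\|\le\sum_a\|\Phi^{1/2}Q_ax\|
=\sum_ap_a^{1/2}\langle\Phi_ax,x\rangle^{1/2}
\le\Bigl(\sum_a\langle\Phi_ax,x\rangle\Bigr)^{1/2}.
\]
Thus $\Phi\le\bigoplus_a\Phi_a$, and
$\bigoplus_a(1+\Phi_a)^{-1}\le(1+\Phi)^{-1}$. It is therefore enough to prove
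\eqref{ind1} and \eqref{ind2} for each tree separately, on the space $Q_a\HH$ and
with $\Phi_a$ in place of $\Phi$. So we may assume that $J_n$ contains all the
$J_\nu$ and that $\HH=\HH_{J_n}$.

Let $E$ be the spectral projection of $\Phi$ for $[0,1]$, and let
$\Phi'=\Phi E$. Then
\begin{equation}\label{pay}
\rank(1-E)\le\tr\Phi-\tr\Phi'.
\end{equation}
Since $\frac12\le(1+\Phi')^{-1}\le1$ and $0\le M_n\le\delta$, the equation
\[
(1+\Phi'')^{-1}=(1+\Phi')^{-1}-M_n
\]
defines an operator $\Phi''\ge0$ with $\|1+\Phi''\|\le(\frac12-\delta)^{-1}$. From
the identity $\Phi''-\Phi'=(1+\Phi'')M_n(1+\Phi')$ we get
\begin{equation}\label{earn}
\tr\Phi''\le\tr\Phi'+c.
\end{equation}
We apply the induction hypothesis to $M_1,\ldots,M_{n-1}$ and $\Phi''$. It yields
$K_1,\ldots,K_{n-1}$ such that the operator $R=M_n+\sum_{\nu<n}(M_\nu-K_\nu)$
satisfies $0\le R\le(1+\Phi')^{-1}$.

Let $\Pi$ be the orthogonal projection onto the range of $R^{1/2}(1-E)$, and put
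$K_n=R^{1/2}\Pi R^{1/2}$. Then $0\le R-K_n\le R$ and $(R-K_n)(1-E)=0$. Hence
\[
R-K_n=E(R-K_n)E\le E(1+\Phi')^{-1}E\le(1+\Phi)^{-1},
\]
which is \eqref{ind1}. As $\rank K_n\le\rank(1-E)$, the inequality \eqref{ind2}
follows from \eqref{pay}, \eqref{earn} and the induction hypothesis.
\end{proof}

Together with Section \ref{sec4} this gives an inequality of Jackson type. The
approximant is not yet causal.

\begin{theorem}\label{jackson}
Let $F$ be a strictly lower triangular block matrix and let $\mu>0$. There is a
block matrix $K$ such that $\|F-K\|\le\mu$ and, for all $t$,
\[
\max\bigl(\rank H_t(K),\,\rank G_t(K)\bigr)\le\frac{600}\mu\|H_t(F)\|_1.
\]
\end{theorem}

\begin{proof}
We may take $\mu=1$. Put $h_t=\|H_t(F)\|_1$, $\delta=10^{-4}N^{-2}$ and
$\HH_t=\Y_{t+1}\oplus\X_t$. Let $F=\sum_IM_I$ as in Proposition \ref{atoms}. The
operator
\[
\begin{pmatrix}(M_IM_I^*)^{1/2}&M_I\\M_I^*&(M_I^*M_I)^{1/2}\end{pmatrix}
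\]
acts on $\HH_I$, is nonnegative, and has trace $2\|M_I\|_1$. We split it into
$\lceil2\|M_I\|_1/\delta\rceil$ equal summands, and list $I$ once for each
summand. There are fewer than $N^2$ distinct intervals. So the number $m(t)$ of
members of the list which contain $t$ satisfies
$\delta m(t)\le12h_t+10^{-4}$.

We apply Lemma \ref{forests} to this list, and Proposition \ref{tree} to each of
the two classes. Let $K$ be the sum, over both classes, of the upper right blocks
of the operators $K_\nu$. If $0\le R\le1$ then $\|R-\frac12\|\le\frac12$, so the
upper right block of $R$ has norm at most $\frac12$. The difference $F-K$ is a
sum of two such blocks, and hence $\|F-K\|\le1$.

The upper right block of $K_\nu$ is carried by $J_\nu$. By \eqref{carried}, the
ranks of $H_t(K)$ and $G_t(K)$ do not exceed
\[
n_t=\sum_{\nu:\,t\in J_\nu}\rank K_\nu\le2\cdot\frac{4\delta}{1-2\delta}\cdot6m(t)
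\le49\,\delta m(t)\le588h_t+0.005.
\]
If $n_t\ge1$, this gives $0.995\,n_t\le588h_t$. So $n_t\le600h_t$ in all cases.
\end{proof}

\section{Error bounds}
\label{sec6}
We can now prove the counterpart of Theorem \ref{dv} for the operator norm. A
singular value above the tolerance costs one state, as before, and a singular
value below it costs the corresponding fraction of a state.

\begin{theorem}\label{main}
Let $T$ be causal and let $\lambda>0$. There is a causal $T'$ such that
$\|T-T'\|\le2402\,\lambda$ and
\begin{equation}\label{states}
\rank H_t(T')\le\sum_{i\ge1}\min\Bigl(1,\frac{\sigma_i(t)}\lambda\Bigr)
\qquad\text{for all }t.
\end{equation}
\end{theorem}

\begin{proof}
Let $r_t$ and $U$ be as in Proposition \ref{completion}, and put
$b_t=\lambda^{-1}\sum_{i>r_t}\sigma_i(t)$. The right side of \eqref{states}
equals $r_t+b_t$. Let $F$ be the strictly upper triangular part of $U$. Then
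$T_1=T-U+F$ is causal and $\rank H_t(T_1)\le r_t$. Since $G_t(F)=G_t(U)$, we have
\[
\|G_t(F)\|\le\lambda,\qquad\|G_t(F)\|_1\le\lambda b_t.
\]
We apply Theorem \ref{jackson} to $F^*$ with $\mu=1200\lambda$ and take adjoints.
This gives a matrix $K$ with $\|F-K\|\le1200\lambda$, for which $H_t(K)$ and
$G_t(K)$ have rank at most $b_t/2$. In particular $\|G_t(K)\|\le1201\lambda$. By
Corollary \ref{causalize} there is a causal $K'$ with $\|K-K'\|\le1201\lambda$ and
$\rank H_t(K')\le b_t$. The causal matrix $T'=T_1-K'$ satisfies \eqref{states},
and
\[
\|T-T'\|=\|U-(F-K)-(K-K')\|\le(1+1200+1201)\lambda.\qedhere
\]
\end{proof}

\begin{remark}\label{nests}
Theorem \ref{main} holds for bounded causal operators between arbitrary Hilbert
spaces equipped with increasing families of projections $P_t$, where $t$ runs
through any totally ordered set and $\sigma_i$ denotes the approximation numbers.
This covers an infinite horizon, continuous time, and all nest algebras. Indeed,
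given finitely many times and finitely many vectors in each space, choose
projections $Q$ and $Q'$ of finite rank which fix these vectors and commute with
the corresponding $P_t$. Then $Q'TQ$ is a finite causal matrix for these times,
and its Hankel singular values do not exceed those of $T$. Its approximants form
a bounded net, and we let $T'$ be a cluster point in the weak operator topology.
The net $Q'TQ$ converges to $T$, and the bound on the norm, the vanishing of a
corner and the bound on the rank of a corner all pass to weak limits.
\end{remark}

\begin{corollary}\label{mean}
Every bounded causal $T$ satisfies \eqref{intro} with $C=2402$. In particular,
for $\alpha>1$,
\[
e_r(T)=O(r^{-\alpha})\quad\text{if and only if}\quad
\sup_t\sigma_r(t)=O(r^{-\alpha}).
\]
\end{corollary}

\begin{proof}
Let $\lambda$ exceed the supremum in \eqref{intro}. For each $t$ there is $k\le r$
with $k+\lambda^{-1}\sum_{i>k}\sigma_i(t)<r+1$, so \eqref{states} gives
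$\rank H_t(T')\le r$. The second assertion follows from \eqref{trivial} and from
\eqref{intro} with $k=\lfloor r/2\rfloor$.
\end{proof}

A bound by the sum of the tail would give only the rate $r^{1-\alpha}$. We show
next that \eqref{intro} cannot be improved, apart from the constant, for any
decay of the singular values.

\begin{theorem}\label{sharp}
Let $s_1\ge s_2\ge\cdots\ge0$, let $r\ge0$, and put
\[
\lambda_r=\min_{0\le k\le r}\frac1{r-k+1}\sum_{i>k}s_i\in[0,\infty].
\]
Then
\[
\tfrac14\lambda_r\le\sup_Te_r(T)\le2402\,\lambda_r,
\]
where the supremum is over all causal block matrices, of any size, such that
$\sigma_i(t)\le s_i$ for all $i$ and $t$.
\end{theorem}

\begin{proof}
The upper bound is contained in Corollary \ref{mean}. Let $0<\eta<\lambda_r/4$.
We construct an admissible $T$ with $e_r(T)\ge\eta$. If $s_{r+1}>2\eta$, then by
\eqref{trivial} it suffices to take $N=2$ and $T_{21}=\diag(s_1,\ldots,s_{r+1})$.
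Otherwise the number $k$ of indices with $s_i>2\eta$ is at most $r$, and we can
choose $n>k$ and $0<\beta<1$ such that
\[
S=\beta\sum_{k<i\le n}s_i>4\eta(r-k+1).
\]

For $0<a<1$ let $v(a)=\sqrt{1-a^2}\,(a^p)_{p\ge0}$. These are unit vectors of
$\ell_2$ which tend weakly to zero as $a\to1$. So there are $a_{k+1},\ldots,a_n$
for which the Gram matrix of the $v(a_i)$ has norm at most $1/\beta$. Put
\[
f_\ell=\beta\sum_{k<i\le n}s_i(1-a_i^2)a_i^{\ell-1},\qquad\ell\ge1,
\]
and let $F$ be the scalar strictly lower triangular $N\times N$ matrix with
entries $f_{i-j}$. Up to the order of its columns, $H_t(F)$ is a submatrix of
$(f_{p+q+1})_{p,q\ge0}=\beta\sum_is_iv(a_i)v(a_i)^*$. Hence
$\sigma_j(H_t(F))\le s_{k+j}\le2\eta$. Let $\X_j=\Y_j=\mathbb C^k\oplus\mathbb C$
and $T=D\oplus F$, where the only nonzero blocks of $D$ are
$D_{t+1,t}=\diag(s_1,\ldots,s_k)$. Then $T$ is admissible.

Suppose that $T'$ is causal of order at most $r$ and that $\|T-T'\|\le\eta$. Let
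$F'$ be the part of $T'$ which leads from the scalar inputs to the scalar
outputs. In $H_t(T')$ we keep the scalar rows and columns, the rows of
$\mathbb C^k$ at time $t+1$, and the columns of $\mathbb C^k$ at time $t$. We
obtain a matrix
\[
\begin{pmatrix}A_t&B_t\\C_t&H_t(F')\end{pmatrix}
\]
of rank at most $r$, in which $\|A_t^{-1}\|\le1/\eta$ and
$\|B_t\|,\|C_t\|\le\eta$. The $B_t$ are disjoint submatrices of a block of
$T'-T$ which has $N$ columns, so $\sum_t\|B_t\|_2^2\le N\eta^2$. Likewise
$\sum_t\|C_t\|_2^2\le N\eta^2$. Thus the operators $Z_t=C_tA_t^{-1}B_t$, which
are zero if $k=0$, satisfy $\|Z_t\|\le\eta$ and $\sum_t\|Z_t\|_1\le N\eta$. The
Schur complement $H_t(F')-Z_t$ has rank at most $r-k$ and norm at most $4\eta$.
Therefore
\begin{equation}\label{nuc}
\sum_t\|H_t(F')\|_1\le N\eta\bigl(4(r-k)+1\bigr).
\end{equation}

For a scalar $N\times N$ matrix $X$ let $\tau(X)$ be the sum of the entries
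$X_{ij}$ with $i-j$ odd. With $u=(1,1,\ldots)$ and $u'=(1,-1,\ldots)$ we have
$2\tau(X)=\langle Xu,u\rangle-\langle Xu',u'\rangle$, so $|\tau(X)|\le N\|X\|$. If
$X$ is causal, then also
\[
|\tau(X)|\le\sum_t\Bigl|\sum_{p\ge0}X_{t+1+p,\,t-p}\Bigr|\le\sum_t\|H_t(X)\|_1.
\]
We apply the first estimate to $F-F'$ and the second to $F'$. By \eqref{nuc},
\[
\tau(F)/N\le\eta\bigl(4(r-k)+2\bigr)<S.
\]
But $\tau(F)/N$ tends to $\sum_{\ell\text{ odd}}f_\ell=S$ as $N\to\infty$. So for
large $N$ no such $T'$ exists.
\end{proof}

\section{Nearly optimal approximants}
\label{sec7}
An individual system may be much easier to approximate than its singular values
indicate. In this section we compete with its actual least error. Given numbers
$k=(k_1,\ldots,k_{N-1})$, let $\mathcal Q(k)$ be the set of block matrices $X$
such that
\[
\rank H_t(X)\le k_t,\qquad\rank G_t(X)\le k_t\qquad\text{for all }t.
\]
These are the quasiseparable matrices of orders at most $k_t$ (see \cite{EG}). Let
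$\mathcal C(k)$ be the set of causal elements of $\mathcal Q(k)$. Both sets are
closed, and distances to them are taken in the operator norm.

\begin{theorem}\label{algo}
Let $k_t\ge0$ be integers and let $\theta>0$. For every block matrix $T$ one can
construct $T'\in\mathcal Q((1+\theta)k)$ such that
\[
\|T-T'\|\le\Bigl(1+\frac{10^4}\theta\Bigr)\dist(T,\mathcal Q(k)).
\]
If $T$ is causal, the same holds with $\mathcal C$ in place of $\mathcal Q$. The
construction requires the solution of at most three semidefinite programs,
together with arithmetic operations and spectral decompositions. The sizes and
the number of all these are polynomial in $d=N+\dim\X+\dim\Y$.
\end{theorem}

\begin{proof}
We may assume that $k_t\le d$. Let $e$ be the distance in question, attained at
$T_0$. Let $\lambda$ be the largest of the numbers $\sigma_{k_t+1}(H_t(T))$ and
$\sigma_{k_t+1}(G_t(T))$. Then $\lambda\le e$. If $\lambda=0$ we take $T'=T$.
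Otherwise, let $U$ and $V$ be given by Proposition \ref{completion} for $T$ and for
$T^*$, with this $\lambda$. In the causal case we take $V=0$. Let $T_1$ be the sum
of the strictly lower triangular part of $T-U$ and the strictly upper triangular
part of $T-V^*$. Then $T_1\in\mathcal Q(k)$, it is causal in the causal case, and
all corners of $T-T_1$ have norm at most $\lambda$.

We now minimize $\gamma$ subject to
\begin{equation}\label{sdp}
\|T-T_1-Y\|\le\gamma,\qquad
\|H_t(Y)\|_1\le4k_t\gamma,\qquad\|G_t(Y)\|_1\le4k_t\gamma\quad\text{for all }t,
\end{equation}
where $Y$ is required to be causal in the causal case. This is a semidefinite
program. The corners of $T_0-T_1$ at time $t$ have rank at most $2k_t$ and norm at
most $e+\lambda\le2e$. So $Y=T_0-T_1$, $\gamma=e$ is feasible, and an optimal pair
$(Y,\gamma)$ has $\gamma\le e$. If $\gamma=0$ or $\theta\ge d$, we can take
$T'=T_1+Y$. Assume that $\gamma>0$ and $\theta<d$.

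In the causal case we apply Theorem \ref{main} to $Y$, with $4\gamma/\theta$ in
place of $\lambda$. We get $Y'\in\mathcal C(\theta k)$ with
$\|Y-Y'\|\le9608\gamma/\theta$. In the general case we keep the block diagonal of
$Y$, and apply Theorem \ref{jackson} with $\mu=4800\gamma/\theta$ to its strictly
lower triangular part and to the adjoint of its strictly upper triangular part.
Each approximant lies in $\mathcal Q(\theta k/2)$, so we get
$Y'\in\mathcal Q(\theta k)$ with $\|Y-Y'\|\le9600\gamma/\theta$. In both cases
$T'=T_1+Y'$ has the required properties.

It remains to count the operations. The proof of Proposition \ref{completion}
consists of $N$ steps of linear algebra in spaces of dimension $O(d^3)$. Theorem
\ref{jackson} is used at most twice. Each time, a decomposition satisfying
\eqref{load} is found by one semidefinite program with fewer than $N^2$ unknown
matrices $M_I$. Moreover, in each use the numbers $h_t=\|H_t(F)\|_1/\mu$ are at most
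$d^2$: they are at most $b_t\le d$ in the proof of Theorem \ref{main}, and at most
$\theta k_t$ in the general case above. So the list of intervals in the proof of
Theorem \ref{jackson} has length at most $\sum_tm(t)=O(d^5)$. The proofs of Lemma
\ref{forests} and Proposition \ref{tree} take a polynomial number of steps for each
member of this list.
\end{proof}

For $\theta=10^4/\varepsilon$ the error in Theorem \ref{algo} is within a factor
$1+\varepsilon$ of the optimum, and the orders are $O(k_t/\varepsilon)$ when
$\varepsilon\le1$. For $\theta=1$ the orders at most double and the factor is an
absolute constant. Finally, for $\theta=1/(1+\max_tk_t)$ the approximant has the
prescribed orders, and the factor is $O(1+\max_tk_t)$, whatever the horizon.

\end{document}
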